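\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{}[section]
\newcommand{\step}[2]{\par\medskip\noindent(#1) \emph{#2}\par\medskip}
\newcommand{\Z}{\mathbb{Z}}

\title{Weightable digraphs in linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{weighting} of a digraph assigns real numbers to its edges so that every directed cycle has total weight one. Berger, Carter and Seymour used six constructions to build all the digraphs that have a weighting, and deduced a recognition algorithm with running time $O(n^6)$. We prove that:
\begin{itemize}
\item four of their constructions can be replaced by a single one;
\item one can decide whether a weighting exists, and find one, in linear time; and
\item a loopless strongly 2-connected digraph can be drawn in the plane with all its edges turning clockwise about the origin if and only if it has a weighting and has no ``asteroidal triple'' of directed cycles.
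\end{itemize}
The last of these answers the question that motivated their paper. Our method also decides in linear time whether a digraph has a directed cycle of even length.
\end{abstract}

\section{Introduction}

Suppose we wish to put a real number on each edge of a digraph so that the numbers on every directed cycle add up to one. Such an assignment is a \emph{weighting}, and a digraph that has one is \emph{weightable}. The first examples come from the plane. A drawing without crossings is \emph{circular} if it avoids the origin and every edge moves monotonically clockwise about the origin. In such a drawing every directed cycle makes exactly one turn, so the angles give a weighting.

Seymour~\cite{Seymour} found the minimal digraphs that are not weightable, the ``weak double-cycles''. Berger, Carter and Seymour~\cite{BCS} then found the structure of the weightable ones. Their main theorem builds every strongly connected weightable digraph from circular digraphs by six constructions: one for digraphs that are not strongly 2-connected, one for 2-vertex cutsets, one for planar digraphs, and three for nonplanar digraphs. It yields a recognition algorithm with running time $O(n^6)$, where $n$ is the number of vertices and edges, and we know of no faster one in the literature. Our first result gives the optimal running time.

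\begin{thm}\label{linear}
There is a deterministic algorithm that, given a digraph $G$, decides in time $O(|V(G)|+|E(G)|)$ whether $G$ is weightable, and if so returns an integer-valued weighting.
\end{thm}

Behind this is a simpler structure theorem. (The remaining terms are defined in later sections.) Splitting each vertex of a digraph into two turns it into a bipartite graph with a perfect matching, and a \emph{square sum} glues two such graphs along a cycle of length four. In each summand, a weighting makes one of the two perfect matchings of this cycle heavier than the other. The sum is \emph{consistent} if the summands agree on which one. This operation replaces the 2-cutset construction and all three nonplanar constructions of~\cite{BCS}.

\begin{thm}\label{structure}
A simple 2-strong digraph is weightable if and only if it can be obtained from diplanar weightable digraphs by repeatedly taking consistent square sums, and then deleting edges.
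\end{thm}

The diplanar summands can be built from circular digraphs by~\cite[7.4]{BCS}. They also have a direct description, which is the one our algorithm uses.

\begin{thm}\label{planar}
Let $G$ be a loopless 1-strong digraph with a diplanar drawing, and let $G^*$ be the dual digraph. Then $G$ is weightable if and only if $G^*$ has a spanning tree $S$ such that, for every face $F$, the faces reachable from $F$ in $G^*$ induce a connected subgraph of $S$.
\end{thm}

The question that motivated~\cite{BCS}, and was left open there, asks for an excluded configuration characterizing the suitably connected digraphs with circular drawings. Three vertices form a \emph{bad triple} if two directed cycles pass through them in opposite cyclic orders. Three pairwise vertex-disjoint directed cycles form an \emph{asteroidal triple} if, whenever the vertices of one are deleted, the other two lie in the same strong component.

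\begin{thm}\label{circular}
A loopless 2-strong digraph has a circular drawing if and only if it has no bad triple and no asteroidal triple.
\end{thm}

Having no bad triple is the same as being weightable. Thus~\ref{circular} resembles the theorem of Lekkerkerker and Boland~\cite{LB}, that the interval graphs are the chordal graphs with no asteroidal triple of vertices, and we have borrowed their term. One cannot replace ``2-strong'' by ``1-strong'': take a nonplanar acyclic digraph with one source and one sink, and add an edge from the sink to the source.

The algorithm also works modulo two, and then it has the following consequence.

\begin{thm}\label{even}
There is a deterministic algorithm that, given a digraph $G$, decides in time $O(|V(G)|+|E(G)|)$ whether $G$ has a directed cycle of even length.
\end{thm}

This problem was shown to be solvable in polynomial time by Robertson, Seymour and Thomas~\cite{RST}, whose algorithm is cubic, and by McCuaig~\cite{McCuaig}. One bottleneck is to find certain 4-vertex cutsets in ``braces''. Hegde~\cite{Hegde} pointed this out, and Hua, Li, Park and Saranurak~\cite{HLPS} asked for a near-linear algorithm to find them. We find them in linear time in Pfaffian braces, which is all that is needed here. Like~\cite{BCS}, we rely on the structure theorem of~\cite{RST}. Our main algorithmic tools are theorems of Korhonen~\cite{Korhonen} and of Holm, Rotenberg and Thorup~\cite{HRT}. Running times refer to the word RAM, and the constants are very large.

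\section{Preliminaries and known results}

Graphs are finite and simple. Digraphs are finite, and are \emph{simple} if they have no loops or parallel edges. We write \emph{dipath} and \emph{dicycle} for directed path and directed cycle. A digraph is \emph{1-strong} if it is strongly connected, and \emph{2-strong} if it also remains so after the deletion of any one vertex. A drawing in the sphere without crossings is \emph{diplanar} if at each vertex the entering edges are consecutive, and a digraph is diplanar if it has such a drawing.

In a graph, $\Gamma(K)$ is the set of vertices outside $K$ with a neighbour in $K$. A \emph{separation} is a pair $(L,R)$ of vertex sets that cover the graph, with no edge between $L\setminus R$ and $R\setminus L$. Its \emph{order} is $|L\cap R|$. In a tree-decomposition $(T,\beta)$, the sets $\beta(t)$ are the \emph{bags}. Each edge $st$ of $T$ defines a separation, and $\beta(s)\cap\beta(t)$ is its \emph{adhesion set}. We often identify a component with its vertex set.

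The following is from~\cite{Seymour} and~\cite[4.1, 5.1]{BCS}.

\begin{thm}\label{known}
For a digraph, it is equivalent to be weightable, to have a $0/1$-valued weighting, and to have no bad triple.
\end{thm}

So we may work with integers. Throughout, $\Lambda$ is $\Z$ or $\Z_2$. A \emph{$\Lambda$-weighting} takes values in $\Lambda$ and sums to $1$ on every dicycle, and ``weighting'' now means $\Z$-weighting. A \emph{tension} is a function of the form $uv\mapsto p(v)-p(u)$. In a 1-strong digraph, a function sums to zero on every dicycle if and only if it is a tension (let $p(v)$ be its sum along any directed walk from a fixed root to $v$). Hence a $\Lambda$-weighting of a 1-strong digraph is unique up to adding a tension.

A \emph{pair} $(H,M)$ consists of a bipartite graph $H$, with colour classes $A,B$, and a perfect matching $M$ of $H$. A simple digraph $G$ has an associated pair. Each vertex $v$ gives vertices $v^+\in A$ and $v^-\in B$ and an edge $v^+v^-\in M$, and each edge $uv$ gives an edge $u^+v^-$. Every pair arises in this way, and we pass freely between $G$ and $(H,M)$. Contracting $M$ turns a planar drawing of $H$ into a diplanar drawing of $G$. A set of vertices of $H$ is \emph{balanced} if it meets $A$ and $B$ equally.

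We call $H$ a \emph{brace} if $|A|=|B|\ge3$ and every nonempty $Y\subseteq A$ satisfies $\Gamma(Y)=B$ or $|\Gamma(Y)|\ge|Y|+2$. Equivalently~\cite[3.1]{RST}, $H$ is connected, has at least six vertices, and every matching with at most two edges extends to a perfect matching. In particular the definition is symmetric in $A,B$, and braces have minimum degree at least three. When $|V(G)|\ge3$, the graph $H$ is a brace if and only if $G$ is 2-strong.

We call $H$ \emph{Pfaffian} if $G$ has a $\Z_2$-weighting. This does not depend on $M$, as we shall see, and it is equivalent to the existence of a Pfaffian orientation of $H$ (see~\cite[Section 4]{BCS}). A \emph{trisector} of $H$ is a balanced set $X$ of four vertices such that $H\setminus X$ has at least three components. We need the following from~\cite{RST}; see also~\cite[10.1, 10.2]{BCS}.

\begin{thm}\label{rst}
A Pfaffian brace with no trisector is planar or is the Heawood graph.
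\end{thm}

If $H$ is the Heawood graph, then for every $M$ the digraph $G$ is isomorphic to the one with vertex set $\Z_7$ and edges $i\to i-1$ and $i\to i+2$~\cite[Section 10]{BCS}. It is not weightable, because $\{0,2,4\}$ is a bad triple.

The next result is the case $k=5$ of Korhonen's algorithm for $k$-lean tree-decompositions~\cite{Korhonen}.

\begin{thm}\label{lean}
Given a graph, one can find in linear time a tree-decomposition in which every adhesion set has size at most four, and such that for every bag $\beta(t)$ and every separation $(L,R)$ of order at most four, one of $L,R$ contains at most four vertices of $\beta(t)$.
\end{thm}

We use this as follows. If $|X|=4$, then for each $t$, all but at most one of the components $C$ left by deleting $X$ satisfy
\begin{equation}\label{unbreak}
|(C\cup X)\cap\beta(t)|\le4.\tag{$*$}
\end{equation}
We also need the main theorem of~\cite{HRT}.

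\begin{thm}\label{oracle}
A planar digraph can be preprocessed in linear time so that one can test in constant time whether there is a dipath from one given vertex to another.
\end{thm}

Finally, planar drawings~\cite{HT}, dominator trees~\cite{AHLT} and minimum spanning trees of planar graphs~\cite{CT} can all be found in linear time.

\section{Basic lemmas}

For matchings $F,F'$, let $F+F'$ be the multigraph formed by the edges of both, with common edges doubled. Its components are paths and cycles. Let $c(F,F')$ be the number of cycles. The paths pair up the vertices that are covered by exactly one of $F,F'$, and we call this the \emph{pairing} of $F+F'$.

A \emph{$\Lambda$-weighting of a pair} $(H,M)$ is a function $w:E(H)\to\Lambda$ such that
\[
w(N)-c(M,N)
\]
has the same value in $\Lambda$ for all perfect matchings $N$ of $H$. This property is preserved by \emph{shifting} at a vertex, that is, by adding a constant to all the edges incident with it. So we can \emph{normalize} $w$ to equal $1$ on $M$. The perfect matchings $N$ correspond to the sets of disjoint dicycles of $G$, and $c(M,N)$ counts these dicycles together with the vertices they miss. It follows that the normalized $\Lambda$-weightings of $(H,M)$ are just the $\Lambda$-weightings of $G$.

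Since $c(M,N)$ counts the cycles of a permutation, $c(M,N)-c(M,N')$ is odd exactly when $N,N'$ differ by an odd permutation. Thus the $\Z_2$-weightings of $(H,M)$ do not depend on $M$.

\begin{thm}\label{exchange}
Let $M$, $N_0\cup F$ and $N_0\cup F'$ be perfect matchings, where $N_0$ is disjoint from $F\cup F'$, and let $M_0\subseteq M$. If $M_0+F$ and $M_0+F'$ have the same pairing, then
\[
c(M,N_0\cup F)-c(M,N_0\cup F')=c(M_0,F)-c(M_0,F').
\]
\end{thm}
\begin{proof}
The cycles of $M+(N_0\cup F)$ that are not cycles of $M_0+F$ are made from the edges of $M\setminus M_0$, the edges of $N_0$, and the paths of $M_0+F$. Their number depends on $F$ only through the pairing. This proves~\ref{exchange}.
\end{proof}

A \emph{square} of $H$ is a cycle $Q$ of length four such that $H\setminus V(Q)$ has a perfect matching. In a brace, every cycle of length four is a square.

\begin{thm}\label{prefer}
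Let $w$ be a $\Lambda$-weighting of $(H,M)$, let $Q$ be a square, and let $P$ be a perfect matching of $H\setminus V(Q)$. Then the pairing of $M+P$ is a perfect matching $q$ of $Q$, and $w(q)=w(q')+1$, where $q'$ is the other perfect matching of $Q$.
\end{thm}
\begin{proof}
There are two paths in $M+P$. Each begins and ends with an edge of $M$, and so joins opposite colour classes. Adding $q$ closes them into two cycles, and adding $q'$ closes them into one. This proves~\ref{prefer}.
\end{proof}

Consequently, if $(H,M)$ is weightable then $q$ does not depend on $P$, and it can be read off from any weighting. We say that $(H,M)$ \emph{prefers} $q$. Every edge of $M\cap E(Q)$ belongs to the preferred matching.

We also need some facts about cutsets in braces. A separation $(L,R)$ is \emph{long} if it has order at most four and $|L\setminus R|,|R\setminus L|\ge3$.

\begin{thm}\label{braces}
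Let $H$ be a brace.
\begin{itemize}
\item[(a)] Let $K,S,K'$ partition $V(H)$, where $K,K'$ are nonempty and no edge joins them. Then $|S|\ge3$, and $|S|\ge4$ if $|K|,|K'|\ge2$.
\item[(b)] If $(L,R)$ is a long separation, then some component $C$ of $H[L\setminus R]$ has $\Gamma(C)=L\cap R$.
\item[(c)] Let $X$ be a balanced set of four vertices with $H\setminus X$ disconnected. Then every component $C$ of $H\setminus X$ is balanced and has $\Gamma(C)=X$. If $H[X]$ is a cycle, then deleting some but not all of these components leaves a brace.
\end{itemize}
\end{thm}
\begin{proof}
Let $K,S,K'$ be as in (a). If $K$ and $K'$ both meet both colour classes, then $\Gamma(K\cap A)\ne B$, and so
\[
|K\cap B|+|S\cap B|\ge|K\cap A|+2 .
\]
The same holds with $A,B$ exchanged, and adding the two inequalities gives $|S|\ge4$. Otherwise we may assume that $K\subseteq A$. Then either $|S|\ge|K|+2$, or $B\subseteq S$ and hence $|S|\ge|A|\ge\max(3,|K|+|K'|)$. This proves (a).

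In (b), the last calculation shows that $L\setminus R$ meets both colour classes. It therefore includes an edge, since otherwise $L\cap R$ would have three vertices of each colour. The component containing this edge has four neighbours by (a).

In (c), no component is a single vertex, because the minimum degree is at least three. So the displayed inequality and its counterpart show that $C$ is balanced, and (a) shows that $\Gamma(C)=X$. Now suppose that $H[X]$ is a cycle, and let $H'$ be obtained by deleting a union $K$ of components. Let $Y\subseteq A\setminus K$ be nonempty, with $\Gamma_{H'}(Y)\ne B\setminus K$. If $Y\cap X=\emptyset$ then $\Gamma_{H'}(Y)=\Gamma_H(Y)$. Otherwise $X\cap B\subseteq\Gamma_{H'}(Y)$, and so
\[
\Gamma_H(Y\cup(K\cap A))\subseteq\Gamma_{H'}(Y)\cup(K\cap B)\ne B.
\]
Since $K$ is balanced, in both cases $|\Gamma_{H'}(Y)|\ge|Y|+2$. This proves~\ref{braces}.
\end{proof}

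\section{Reduction to the 2-strong case}

The next lemma is essentially~\cite[6.1]{BCS}. We need it with an explicit formula, and also modulo two.

\begin{thm}\label{tight}
Let $G$ be loopless and 1-strong, and let $\{c\},V_1,V_2$ partition $V(G)$, with no edge from $V_2$ to $V_1$. For $i=1,2$, obtain $G_i$ by identifying all vertices outside $V_i$ with $c$ and deleting loops. Then $G$ has a $\Lambda$-weighting if and only if $G_1,G_2$ have $\Lambda$-weightings $w_1,w_2$; and then one is given by
\[
w(e)-1=\sum_{i:\,e\in E(G_i)}(w_i(e)-1).
\]
\end{thm}
\begin{proof}
A dicycle of $G$ either lies within some $V_i\cup\{c\}$, or passes through $c$ and has exactly one edge from $V_1$ to $V_2$. In the second case it gives dicycles of $G_1$ and $G_2$ that share just this edge, and its weight is $1+1-1$. So the formula works.

Conversely, let $w$ be a $\Lambda$-weighting of $G$. For each $v\in V_2$ choose a dipath $P_v$ from $v$ to $c$; it avoids $V_1$. Adding $w(P_v)$ to the weight of each edge from $V_1$ to $v$ gives a $\Lambda$-weighting of $G_1$. The argument for $G_2$ is symmetric. This proves~\ref{tight}.
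\end{proof}

We apply this lemma in bulk by means of dominator trees. Similar auxiliary digraphs are used in~\cite{GILP} to find 2-connected blocks.

\begin{thm}\label{reduce}
Given a 1-strong digraph $G$, one can find in linear time a list of simple 2-strong digraphs, of linear total size, such that $G$ has a $\Lambda$-weighting if and only if they all do. From $\Lambda$-weightings of them, one can compute a $\Lambda$-weighting of $G$ with linearly many additions and subtractions.
\end{thm}
\begin{proof}
At every stage we delete loops, which receive weight one, and merge parallel edges, which receive equal weights. Call a digraph with a root $r$ \emph{out-flat} if for all distinct $u,v\ne r$ there is a dipath from $r$ to $v$ avoiding $u$. Define \emph{in-flat} similarly, with dipaths from $v$ to $r$.

\step{1}{We can reduce to out-flat digraphs.}

Choose a root $r$ and compute the dominator tree. The descendants of $u$ in this tree, including $u$, form the set $\Delta(u)$ of vertices $v$ such that every dipath from $r$ to $v$ contains $u$. Every edge entering $\Delta(u)$ has head $u$, so~\ref{tight} applies at $u$, with $V_1=\Delta(u)\setminus\{u\}$. Applying it at every non-leaf $u\ne r$ produces a digraph $G_c$ for each non-leaf $c$. It is obtained by identifying $V(G)\setminus\Delta(c)$ with $c$, and $\Delta(u)$ with $u$ for each child $u$ of $c$. With root $c$ it is out-flat: if $u,v$ are distinct children of $c$, some dipath from $r$ to $v$ avoids $u$, and hence avoids $\Delta(u)$.

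Let $e=uv$ be an edge. Either $v=r$ or the parent of $v$ is an ancestor of $u$. So the tree path from $u$ to $v$ consists of upward steps followed by at most one downward step. The edge $e$ survives in $G_c$ exactly when this path uses a tree edge between $c$ and a child of $c$. In every such $G_c$ it becomes the edge from that child to $c$, except in the one containing the downward step. Thus after parallel edges are merged, the digraphs $G_c$ have at most $|V(G)|+|E(G)|$ edges in total. One traversal of the tree finds the last upward step of every such path, and a second determines which child-to-parent edges are present.

By~\ref{tight}, we may take $w(e)-1$ to be the sum of $w_c(e)-1$ over all $G_c$ in which $e$ survives. Apart from one term this is a sum along an upward tree path, and prefix sums give it in constant time. This proves (1).

\step{2}{We can reduce to digraphs that are both out-flat and in-flat.}

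Apply (1) to each $G_c$, with root $c$ and all edges reversed. The resulting digraphs are in-flat. Let $u,v$ be distinct non-root vertices of one of them, and take a dipath of $G_c$ from $c$ to $v$ avoiding $u$. Every edge leaving the set identified with $u$ has tail $u$, so the dipath avoids this set. Its image is a walk from the new root to $v$ avoiding $u$. This proves (2).

\medskip
Now let $G$ be out-flat and in-flat, with root $r$. Use~\ref{tight} at $r$ to split off the strong components $K$ of $G\setminus r$ in topological order. The digraph for $K$ is obtained by identifying $V(G)\setminus K$ with $r$, and each edge survives in at most two of these digraphs. Deleting $r$ from one of them leaves $K$. After the deletion of any other vertex, every remaining vertex still has dipaths to and from $r$. So they are all 2-strong. This proves~\ref{reduce}.
\end{proof}

\section{The planar case}

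In this section $G$ is loopless and 1-strong, with at least two vertices, and has a fixed diplanar drawing. The dual $G^*$ has an edge from the face on the left of $e$ to the face on its right, for each $e\in E(G)$. It is connected, and it is acyclic because every edge of $G$ is in a dicycle. The edges entering a vertex $v$ correspond to a dipath of $G^*$, and the edges leaving $v$ correspond to another dipath with the same ends. We call these ends the \emph{first} and \emph{last} faces at $v$.

A set $U$ of faces is \emph{closed} if no edge of $G^*$ leaves it. For instance, the set $U_F$ of faces reachable from $F$ (including $F$) is closed. For closed $U$, let $\partial U$ be the set of edges of $G$ whose duals enter $U$. At each vertex, $\partial U$ has either no edges, or one entering and one leaving edge. So $\partial U$ is a union of disjoint dicycles, say $j(U)$ of them. Conversely, every dicycle equals $\partial U$ for the closed set $U$ of faces on its right. Let $\kappa(U)$ be the number of weak components of $G^*[U]$. Define
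\[
\varepsilon(F)=1-|\{e: F\text{ is on the right of }e\}|+|\{v: F\text{ is the last face at }v\}|.
\]

\begin{thm}\label{euler}
Every closed set $U$ satisfies $j(U)=2\kappa(U)-\sum_{F\in U}\varepsilon(F)$.
\end{thm}
\begin{proof}
The closures of the faces in $U$ form $\kappa(U)$ spheres with holes, with $j(U)$ holes in total. An edge belongs to this surface exactly when the face on its right is in $U$, and a vertex belongs to it exactly when its last face is in $U$. So the Euler characteristic equals both $2\kappa(U)-j(U)$ and $\sum_{F\in U}\varepsilon(F)$. This proves~\ref{euler}.
\end{proof}

For a function $w$ on $E(G)$, let $\phi_w(F)$ be the weight of the dual edges entering $F$ minus the weight of those leaving $F$. Then $w(\partial U)=\sum_{F\in U}\phi_w(F)$. Hence $w$ is a $\Lambda$-weighting if and only if $\sum_{F\in U}\phi_w(F)=j(U)$ in $\Lambda$ for every closed $U$. Every $\Lambda$-valued function on the faces with total zero equals $\phi_w$ for some $w$, and we can find $w$ in linear time by working inwards from the leaves of a spanning tree of $G^*$.

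\begin{proof}[Proof of~\ref{planar}]
Let $S$ be a spanning tree of $G^*$, and let $m(F)$ be the number of its edges with tail $F$. If $U$ is closed, then $S[U]$ has $\sum_{F\in U}(1-m(F))$ components.

Suppose that $S[U_F]$ is connected for every $F$. Then the ends of each edge of $G^*[U]$ are joined in $S[U]$, and so $\kappa(U)=\sum_{F\in U}(1-m(F))$. By~\ref{euler}, the function $2-2m-\varepsilon$ sums to $j(U)$ over every closed $U$. In particular it has total zero, so it equals $\phi_w$ for some $w$, and this $w$ is a weighting.

Conversely, let $w$ be a weighting and put $\gamma=(\phi_w+\varepsilon)/2$. By~\ref{euler}, $\kappa(U)=\sum_{F\in U}\gamma(F)$ for every closed $U$. Number the faces $F_1,F_2,\dots$ so that each set $U_i=\{F_1,\dots,F_i\}$ is closed. Let $S$ be a minimum spanning tree of $G^*$, where the cost of an edge is the index of its tail. The edges of cost at most $i$ are those of $G^*[U_i]$, and so $S[U_i]$ has $\kappa(U_i)$ components. Since this holds for all $i$, we have $\gamma=1-m$. Therefore $S[U]$ has $\kappa(U)$ components for every closed $U$, and in particular each $S[U_F]$ is connected. This proves~\ref{planar}.
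\end{proof}

\begin{thm}\label{planaralg}
Given $G$ and its diplanar drawing, one can in linear time find a $\Lambda$-weighting of $G$ or determine that there is none.
\end{thm}
\begin{proof}
For $\Lambda=\Z_2$ we solve $\phi_w=\varepsilon$ modulo two, which works by~\ref{euler}. (This is a form of Kasteleyn's theorem~\cite{Kasteleyn}.)

For $\Lambda=\Z$, compute the minimum spanning tree $S$ of the previous proof. It suffices to test whether every $S[U_F]$ is connected, because that proof then supplies a weighting. Root $S$. A nonempty set is connected in $S$ exactly when it has only one \emph{top}, meaning a member that is the root or has its parent outside the set. Process the faces in the order $F_1,F_2,\dots$. When we reach $F$, we know the unique top of $U_{F'}$ for each out-neighbour $F'$ of $F$. These tops and $F$ itself are the only possible tops of $U_F$, and each can be tested with one reachability query in $G^*$. By~\ref{oracle} the total time is linear. This proves~\ref{planaralg}.
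\end{proof}

\section{The nonplanar composition}

We first exclude a crossing over a square. A related configuration is excluded in the proof of~\cite[12.2]{BCS}.

\begin{thm}\label{nocross}
Let $(H,M)$ be weightable, and let $x_1x_2x_3x_4$ be a square with $x_3x_4\in M$. Then there do not exist disjoint paths $L_1$ from $x_1$ to $x_3$ and $L_2$ from $x_2$ to $x_4$, each with edges alternately in and not in $M$, starting with an edge of $M$.
\end{thm}
\begin{proof}
Suppose they exist. Take a normalized weighting $w$, and put $a_i=w(E(L_i)\setminus M)$. The three cycles
\[
L_1\cup\{x_3x_4,x_4x_1\},\qquad L_2\cup\{x_4x_3,x_3x_2\},\qquad L_1\cup L_2\cup\{x_3x_4,x_2x_1\}
\]
are $M$-alternating, and so correspond to dicycles. Thus $a_1+w(x_4x_1)$, $a_2+w(x_2x_3)$ and $a_1+a_2+w(x_1x_2)$ all equal $1$. Since $w(x_3x_4)=1$, it follows that
\[
w(x_4x_1)+w(x_2x_3)=2-a_1-a_2=w(x_1x_2)+w(x_3x_4),
\]
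contrary to~\ref{prefer}. This proves~\ref{nocross}.
\end{proof}

Now let $(H,M)$ be a pair with $H=H_1\cup H_2$, where $H_1\cap H_2$ is a square $Q$ of both $H_1$ and $H_2$. (The graph $H$ is then a 4-sum in the sense of~\cite{RST}.) Put $X=V(Q)$. Let $E_i$ be the set of edges with an end in $V(H_i)\setminus X$, and let $S_i$ be the set of vertices in $X$ covered by $M\cap E_i$. The sets $S_1,S_2$ are disjoint and balanced.

A \emph{trace} of $M$ on $H_1$ is the union of $M\cap E(H_1)$ and a perfect matching of $Q[S_2]$. There are two traces if $S_2=X$, and otherwise only one. Traces on $H_2$ are defined similarly. If $M_1,M_2$ are traces on $H_1,H_2$, we call $(H,M)$ a \emph{square sum} of $(H_1,M_1)$ and $(H_2,M_2)$. It is \emph{consistent} if both summands are weightable and they prefer the same matching of $Q$. We use the same terms for the corresponding digraphs.

\begin{thm}\label{sum}
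In this notation, $(H,M)$ is weightable if and only if there are traces $M_1,M_2$ for which the square sum is consistent. In that case, any weightings $w_1,w_2$ of the summands agree on $Q$ after shifting $w_2$ at the vertices in $X$, and together they then form a weighting of $(H,M)$. The same holds for $\Z_2$-weightings, with arbitrary traces and with no condition on preferences.
\end{thm}
\begin{proof}
Fix a perfect matching $P$ of $H_2\setminus X$, and put $M_0=M\cap E_2$. The pairing of $M_0+P$ is a perfect matching of $Q[S_2]$, and so defines a trace $M_1^*$ on $H_1$. For every perfect matching $N_1$ of $H_1$,
\begin{equation}\label{restrict}
c(M,N_1\cup P)=c(M_1^*,N_1)+c(M_0,P).\tag{$\dagger$}
\end{equation}
So a weighting $w$ of $(H,M)$ restricts to a weighting of $(H_1,M_1^*)$, and similarly for $H_2$. Both summands prefer the matching of $Q$ that is heavier under $w$. This proves the ``only if'' part.

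Now suppose that the sum is consistent. By~\ref{prefer}, $w_1$ and $w_2$ have the same alternating sum around $Q$, so they agree on $Q$ after shifting. Let $w$ be their union.

\step{1}{$w(N)-c(M,N)$ is constant over the perfect matchings $N$ that include $P$.}

By~\eqref{restrict} it suffices to show that $M_1=M_1^*$, and we may assume that $S_2=X$. Then $M_2=M_0$, so the pairing of $M_0+P$ is the matching preferred by $(H_2,M_2)$. Also $M_1\cap E(Q)$ is the matching preferred by $(H_1,M_1)$. These are equal, and this proves (1).

\medskip
Let $N$ be any perfect matching of $H$. Put $F=N\cap E_2$, and let $Y$ be the set of vertices in $X$ covered by $F$. It is balanced.

\step{2}{There is a perfect matching $F_0$ of $Q[Y]$ such that $M_0+F$ and $M_0+F'$ have the same pairing, where $F'=P\cup F_0$.}

Both are pairings of the symmetric difference of $S_2$ and $Y$. So any $F_0$ will do unless $Y=X\setminus S_2$. If $Y=X$, the paths of $M_0+F$ have odd length, and we take their pairing as $F_0$. If $S_2=X$, both pairings equal the matching preferred by $(H_2,M_2)$. In the remaining case we may write $Q=x_1x_2x_3x_4$ with $S_2=\{x_1,x_2\}$ and $Y=\{x_3,x_4\}$; and then $x_3x_4\in M_2$. A path of $M_0+F$ from $S_2$ to $Y$ has even length. So the pairing of $M_0+F$ is $\{x_1x_2,x_3x_4\}$ or $\{x_1x_3,x_2x_4\}$, and the second is excluded by~\ref{nocross} applied to $(H_2,M_2)$. The first is the pairing of $M_0+F'$, where $F_0=\{x_3x_4\}$. This proves (2).

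\medskip
Let $N'=(N\setminus F)\cup F'$. Extend $F$ and $F'$ to perfect matchings $N_2,N_2'$ of $H_2$ by adding the same perfect matching of $Q[X\setminus Y]$ to each. Applying~\ref{exchange} in $H$ and in $H_2$ gives
\[
c(M,N)-c(M,N')=c(M_2,N_2)-c(M_2,N_2')=w(F)-w(F')=w(N)-w(N').
\]
Since $P\subseteq N'$, it follows from (1) that $w$ is a weighting.

Modulo two, the choice of traces is irrelevant, and $w_1(E(Q))=w_2(E(Q))=1$ by~\ref{prefer}. The first equality in the last display holds modulo two for every choice of $F_0$, since both sides give the parity of the permutation taking $F$ to $F'$. So the same proof works. This proves~\ref{sum}.
\end{proof}

\section{Trisectors}

To use~\ref{sum} at a trisector, we must first add the edges of the square. Modulo two, versions of the next few facts appear in Sections 6 and 8 of~\cite{RST}. We write a trisector as $X=\{x_1,x_2,x_3,x_4\}$ with $x_1,x_3\in A$, and we write $Q_X$ for the cycle $x_1x_2x_3x_4$, whose edges need not be present.

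\begin{thm}\label{matchings}
Let $X$ be a trisector of a brace $H$, and let $C$ be a component of $H\setminus X$. Then $C$ has a perfect matching. For all $x\in X\cap A$ and $x'\in X\cap B$, the graph $H[C\cup\{x,x'\}]$ has a perfect matching that does not contain $xx'$.
\end{thm}
\begin{proof}
Let $C_1,C_2,C_3$ be distinct components. Take an edge from $x_1$ to $C_1$ and an edge from $x_4$ to $C_2$, and extend them to a perfect matching. The components are balanced, so $x_2$ is matched into $C_1$ and $x_3$ into $C_2$. Hence $C_3$ is matched to itself. By symmetry, this proves~\ref{matchings}.
\end{proof}

\begin{thm}\label{addedge}
Let $(H,M)$ be a pair, where $H$ is a brace with a trisector $X$. Then every $\Lambda$-weighting of $(H,M)$ extends to a $\Lambda$-weighting of $(H\cup Q_X,M)$.
\end{thm}
\begin{proof}
It suffices to add one missing edge, say $e=x_1x_2$. Let $w$ be a $\Lambda$-weighting of $(H,M)$. We must show that
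\[
\delta(N)=w(N)-c(M,N\cup\{e\})
\]
is constant over the perfect matchings $N$ of $H\setminus\{x_1,x_2\}$, for then there is a suitable value for $w(e)$.

Let $C_1,C_2,C_3,\dots$ be the components of $H\setminus X$. Let $S_i$ be the set of vertices in $X$ matched by $M$ into $C_i$. These sets are disjoint and balanced, so we may assume that $S_1,S_2\ne\{x_3,x_4\}$.

\step{1}{For $i=1,2$ there is a function $f_i$ such that $\delta(N)=f_i(N_i)$ whenever $N$ includes a perfect matching $N_i$ of $C_i$.}

Fix a perfect matching $F$ of $H[C_i\cup\{x_1,x_2\}]$, and let $M_0$ be the set of edges of $M$ with an end in $C_i$. The symmetric difference of $S_i$ and $\{x_1,x_2\}$ has at most two members. So $M_0+F$ and $M_0+(N_i\cup\{e\})$ have the same pairing. Now $N'=(N\setminus N_i)\cup F$ is a perfect matching of $H$, and~\ref{exchange} gives
\[
\delta(N)=\bigl(w(N')-c(M,N')\bigr)-\bigl(w(F)-c(M_0,F)\bigr)+\bigl(w(N_i)-c(M_0,N_i\cup\{e\})\bigr).
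\]
The first two terms do not depend on $N$. This proves (1).

\medskip
Let $N_1,N_2$ be any perfect matchings of $C_1,C_2$. By~\ref{matchings} some $N$ includes them both, with $x_3,x_4$ matched into $C_3$. Thus $f_1(N_1)=f_2(N_2)$, and so $f_1,f_2$ are constant and equal. Finally, every $N$ matches $x_3,x_4$ to each other or into the same component, and so includes a perfect matching of $C_1$ or of $C_2$. This proves~\ref{addedge}.
\end{proof}

\begin{thm}\label{sparse}
Let $H$ be a Pfaffian brace. No two vertices of $H$ have three common neighbours. If $X$ is a trisector, then no vertex outside $X$ has two neighbours in $X$. Consequently each component of $H\setminus X$ has minimum degree at least two, and has at least four vertices.
\end{thm}
\begin{proof}
By~\ref{prefer}, a $\Z_2$-weighting gives every square total weight one. The three squares of a $K_{2,3}$ cover each of its edges twice, so there is no $K_{2,3}$ subgraph. The second assertion follows by applying the first to $H\cup Q_X$, which is a Pfaffian brace by~\ref{addedge}. This proves~\ref{sparse}.
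\end{proof}

\begin{thm}\label{long}
Let $X$ be a trisector of a Pfaffian brace $H$, and let $(L,R)$ be a long separation. Then $X\subseteq L$ or $X\subseteq R$; and $(L\cap R)\setminus X$ is included in one component of $H\setminus X$.
\end{thm}
\begin{proof}
Put $S=L\cap R$, and suppose that $X$ meets both $L\setminus R$ and $R\setminus L$. Every component $C$ of $H\setminus X$ has $\Gamma(C)=X$, and therefore meets $S$. There are at least three components, so $|S\cap(C\cup X)|\le2$ for every $C$, and $|S\cap C|=1$ for all but at most one $C$. Also
\[
\Gamma(C\setminus R)\subseteq(X\setminus R)\cup(S\cap(C\cup X)).
\]
Suppose that the right side has at most three members. Then $C\setminus R$ has at most one vertex, by~\ref{braces}(a). If it has one, then that vertex has at most one neighbour in $X$ by~\ref{sparse}, and so $|S\cap C|=2$.

If $|X\setminus R|=1$, this applies to every $C$ and gives $|L\setminus R|\le2$, a contradiction. So $|X\setminus R|\ge2$, and similarly $|X\setminus L|\ge2$. Hence both sets have size two, and $S\cap X=\emptyset$. But then a component $C$ with $|S\cap C|=1$ has $C\setminus R=C\setminus L=\emptyset$, contrary to~\ref{sparse}.

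We may therefore assume that $X\subseteq R$. By~\ref{braces}(b), some connected subgraph disjoint from $X$ has every vertex in $S$ as a neighbour. This proves~\ref{long}.
\end{proof}

\section{Finding the decomposition}

We shall split a brace at all its trisectors at once, using~\ref{lean} twice. The first use only locates the trisectors.

\begin{thm}\label{listing}
Given a brace $H$, one can compute in linear time a list of $O(|V(H)|)$ sets, each of size at most four, with the following property. If $H$ is Pfaffian, then the list contains every trisector, and every set in the list equals $L\cap R$ for some long separation $(L,R)$.
\end{thm}
\begin{proof}
By~\ref{sparse} we may assume that $|V(H)|\ge9$. Take $(T,\beta)$ as in~\ref{lean}. Call an edge of $T$ \emph{long} if its separation is long; these edges can be found by counting vertices in subtrees. Every other edge has exactly one \emph{small} side, containing at most two vertices outside the adhesion set. Direct it away from its small side.

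If an edge is directed away from a node, then all other edges at that node are directed towards it. So each component of the forest obtained by deleting the long edges has a unique node $t$ with no outgoing edge. Let $W_t$ be the union of the bags in this component. Each vertex in $W_t\setminus\beta(t)$ lies on the small side of an edge at $t$, and hence has at least two neighbours in $\beta(t)$.

Obtain $J_t$ from $H[W_t]$ by making the adhesion set of each long edge at $t$ into a clique. These graphs have linear total size. We list:
\begin{itemize}
\item the adhesion sets of the long edges; and
\item for each $t$, every balanced set $X$ of size four such that $J_t\setminus X$ has at least three components, two of which have at most $16$ vertices and have neighbourhood $X$.
\end{itemize}
To find the sets of the second kind, enumerate the connected sets $K$ of $J_t$ with $|K|\le16$ in which every vertex has degree at most $19$. Each vertex is in a bounded number of such sets. Keep those for which $\Gamma_{J_t}(K)$ is balanced and of size four, and group them by neighbourhood using radix sort. List $X$ if it is the neighbourhood of two sets $K,K'$ with $K\cup K'\cup X\ne W_t$. All this takes linear time.

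Now assume that $H$ is Pfaffian. Distinct components of $J_t\setminus X$ lie in distinct components of $H\setminus X$. So every set of the second kind is a trisector, and by~\ref{sparse} it comes from a long separation.

Let $X$ be a trisector that is not of the first kind. By~\ref{long}, no long edge separates two vertices in $X$, so $X\subseteq W_t$ for some $t$. Every component $C$ of $H\setminus X$ meets $W_t$, since otherwise $X=\Gamma(C)$ would be the adhesion set of a long edge at $t$. The set $C\cap W_t$ is connected in $J_t$ and has every vertex in $X$ as a neighbour. By~\ref{long}, no edge of $J_t$ joins two of these sets, so they are the components of $J_t\setminus X$.

At least two components $C$ satisfy~\eqref{unbreak}. For such a component, each vertex of $(C\cap W_t)\setminus\beta(t)$ has two neighbours in the set $(C\cup X)\cap\beta(t)$, which has size at most four. By~\ref{sparse} there are at most $2\binom42=12$ such vertices. Hence $|C\cap W_t|\le16$, and so $X$ is listed. This proves~\ref{listing}.
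\end{proof}

A \emph{square decomposition} of a brace $H$ is a tree-decomposition $(T,\beta)$ in which no bag includes another, and every adhesion set is balanced, has size four, and is included in at least three bags. Let $H^+$ be obtained from $H$ by adding $Q_X$ for each adhesion set $X$. The graphs $H^+[\beta(t)]$ are the \emph{pieces}.

Each adhesion set is a trisector of $H^+$, and so also of every graph between $H$ and $H^+$. By~\ref{addedge}, $(H,M)$ has a $\Lambda$-weighting if and only if $(H^+,M)$ does. By~\ref{braces}(c), the union of the pieces in any subtree of $T$ is a brace. Thus we can remove leaf pieces one at a time, and~\ref{sum} applies at each step.

\begin{thm}\label{decomp}
Given a brace $H$ other than the Heawood graph, one can in linear time either find a square decomposition with planar pieces, or determine that $H$ is not Pfaffian.
\end{thm}
\begin{proof}
Obtain $H'$ from $H$ by making each set listed in~\ref{listing} into a clique, and apply~\ref{lean} to $H'$. By contracting edges of the tree, we may assume that no bag of the resulting decomposition $(T,\beta)$ includes another. Keep each edge of $T$ whose adhesion set is balanced, has size four, and is included in at least three bags. Contract all the other edges, taking unions of bags. The result is a square decomposition of $H$. Since $T$ has at most $|V(H)|$ nodes, the pieces have linear total size, and we can construct them and test their planarity in linear time. It remains to show that the pieces are planar when $H$ is Pfaffian.

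\step{1}{If $H$ is Pfaffian and $X$ is a trisector of $H$, then no piece meets two components of $H\setminus X$.}

By~\ref{listing} and~\ref{long}, $X$ is a clique of $H'$, and $H'\setminus X$ has the same components as $H\setminus X$. So the nodes of $T$ whose bags include $X$ form a nonempty subtree $T_X$. Each of its edges has adhesion set $X$. By~\eqref{unbreak}, each of its bags meets at most one component.

Every component $C$ meets some bag of $T_X$. For otherwise $C$ would lie beyond an edge leaving $T_X$, and the adhesion set of that edge would include $\Gamma(C)=X$, which is impossible. Thus $T_X$ has at least three nodes, and all its edges are kept. Deleting these edges from $T$ leaves subtrees that each contain one node of $T_X$, and each component of $H\setminus X$ meets the bags of only one of these subtrees. So the bags of each subtree meet at most one component. This proves (1).

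\medskip
Each piece $J$ is a Pfaffian brace, by~\ref{addedge} and~\ref{sum}. Suppose that $J$ has a trisector $Y$. By~\ref{sparse}, no vertex of $J\setminus Y$ has two neighbours in $Y$. Hence $Q_X\setminus Y$ is connected or null, for each adhesion set $X$ of $J$. It follows that distinct components of $J\setminus Y$ lie in distinct components of $H^+\setminus Y$, and hence of $H\setminus Y$, contrary to (1). So $J$ has no trisector. Also $J$ is not the Heawood graph, because either $J=H$ or $J$ has a cycle of length four. By~\ref{rst}, $J$ is planar. This proves~\ref{decomp}.
\end{proof}

\begin{proof}[Proof of~\ref{structure}]
The ``if'' part follows from~\ref{sum}. For the converse, we may assume that the digraph has at least three vertices. Let $(H,M)$ be its pair. Then $H$ is a Pfaffian brace and is not the Heawood graph. Take a square decomposition with planar pieces. The pair $(H^+,M)$ is weightable, and by applying~\ref{sum} repeatedly at leaves we express it by consistent square sums of the pieces. Deleting the added edges gives $(H,M)$. This proves~\ref{structure}.
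\end{proof}

\section{Circular drawings}

In this section $G$ is a simple 2-strong weightable digraph with at least three vertices, and $(H,M)$ is its pair. If $H$ is planar, we draw $G$ by contracting $M$ in a drawing of $H$. A face is \emph{directed} if it is a source or sink of $G^*$.

\begin{thm}\label{threefaces}
If $H$ is planar and there are three directed faces, then $G$ has an asteroidal triple.
\end{thm}
\begin{proof}
By~\ref{braces}(a), $H$ is 3-connected, and so its faces are bounded by distinct induced non-separating cycles~\cite{Tutte}. For a directed face this cycle is $M$-alternating. So each directed face of $G$ is bounded by an induced dicycle $Z$, and $G\setminus V(Z)$ is nonnull and weakly connected.

\step{1}{For each such $Z$, the digraph $G\setminus V(Z)$ is 1-strong.}

By reflecting the drawing if necessary, we may assume that $Z$ bounds a sink $F$ of $G^*$. Then $F$ is the last face at each $v\in V(Z)$. Let $F_v$ be the first face at $v$. Let $e$ be an edge of $G\setminus V(Z)$, with $\lambda$ on its left and $\rho$ on its right. It suffices to find a closed set $U$ that contains $\rho$, does not contain $\lambda$, and contains all or none of the faces at each $v\in V(Z)$. For then $\partial U$ includes a dicycle through $e$ that avoids $Z$.

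If $F\notin U_\rho$, take $U=U_\rho$. Otherwise let $U$ be the union of $U_\rho$ and the sets $U_{F_v}$ for $v\in V(Z)$. We must check that $\lambda\notin U_{F_v}$. Since $G$ is 2-strong, $e$ lies in a dicycle avoiding $v$. The faces on the right of this dicycle form a closed set that contains $\rho$ but not $\lambda$. This set contains $F$, hence all the faces at $v$, and hence all of $U_{F_v}$. This proves (1).

\step{2}{The dicycles $Z,Z'$ bounding two directed faces are vertex-disjoint.}

If not, some common vertex $v$ has different successors $a$ in $Z$ and $a'$ in $Z'$. As the dicycles are induced, $a\notin V(Z')$ and $a'\notin V(Z)$. Moreover $a'$ has in-degree at least two, and so has an in-neighbour $z\notin V(Z')$. By (1) there is a dipath from $a$ to $z$ avoiding $Z'$. Together with the edges $va,za'$ and the part of $Z'$ from $a'$ to $v$, it forms a dicycle through $v,a,a'$ in this order. Symmetrically there is a dicycle through $v,a',a$ in this order, contrary to~\ref{known}. This proves (2).

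\medskip
By (1) and (2), the boundaries of any three directed faces form an asteroidal triple. This proves~\ref{threefaces}.
\end{proof}

\begin{thm}\label{nonplanarAT}
If $H$ is not planar, then $G$ has an asteroidal triple.
\end{thm}
\begin{proof}
We use induction on $|V(G)|$. By~\ref{rst}, $H$ has a trisector $X=\{x_1,\dots,x_4\}$. Let $x_1=y_1^+$, $x_2=y_2^-$, $x_3=y_3^+$ and $x_4=y_4^-$; the vertices $y_i$ need not all be distinct. Let $C_1,C_2,C_3,\dots$ be the components of $H\setminus X$, and let $S_i$ be the set of vertices in $X$ matched by $M$ into $C_i$. Put $H_i=H[C_i\cup X]\cup Q_X$. It is a brace by~\ref{braces}(c). By~\ref{addedge} and~\ref{sum}, it forms a weightable pair with some trace $M_i$ of $M$.

If $S_i=\emptyset$, we call $C_i$ \emph{pure}, and write $D_i$ for the corresponding subdigraph of $G$. Every edge entering $D_i$ has tail $y_1$ or $y_3$, and every edge leaving it has head $y_2$ or $y_4$. Since $G$ is 2-strong, each vertex of $D_i$ can be reached from both $y_1$ and $y_3$, and can reach both $y_2$ and $y_4$, by dipaths with interior in $D_i$. By~\ref{sparse}, $D_i$ includes a dicycle $Z_i$.

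A \emph{return} is a dipath from $\{y_2,y_4\}$ to $\{y_1,y_3\}$, possibly of length zero. The following are immediate from these remarks.

\step{1}{If $C_i$ is pure and $P$ is a return, then $V(D_i)\cup V(P)$ induces a 1-strong subdigraph. If $C_i$ and another component are both pure, then $G\setminus V(D_i)$ is 1-strong.}

If every component is pure, then $y_1\in\{y_2,y_4\}$, so $y_1$ is a return and $Z_1,Z_2,Z_3$ form an asteroidal triple. So we may assume that $|S_1|\in\{2,4\}$.

\step{2}{If $|S_1|=2$, then $G$ has an asteroidal triple.}

We may assume that $S_1=\{x_1,x_2\}$. Let $M_0$ be the set of edges of $M$ with an end in $C_1$. Let $F$ be a perfect matching of $H[C_1\cup\{x_3,x_4\}]$ as in~\ref{matchings}. By parity and~\ref{nocross} applied to $(H_1,M_1)$, the pairing of $M_0+F$ is $\{x_1x_2,x_3x_4\}$. Its two paths give a return $P_{21}$ from $y_2$ to $y_1$ and, disjoint from it, a dipath $P_{34}$ from $y_3$ to $y_4$ (a dicycle if $y_3=y_4$). All their edges come from edges with an end in $C_1$.

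If $y_3=y_4$, then $C_2,C_3$ are pure, and (1) shows that $P_{34},Z_2,Z_3$ form an asteroidal triple. Otherwise we may assume that $S_2=\{x_3,x_4\}$, so $C_3$ is pure. In the same way $C_2$ gives a return $P_{43}$ from $y_4$ to $y_3$ and a disjoint dipath $P_{12}$ from $y_1$ to $y_2$. The dicycles
\[
P_{12}\cup P_{21},\qquad P_{34}\cup P_{43},\qquad Z_3
\]
are pairwise disjoint. Each of the first two includes a return, and so lies in a strong component with $Z_3$ when the other is deleted. Finally, $M_0$ and a perfect matching of $H[C_1\cup\{x_2,x_3\}]$ give a dipath from $y_3$ to $y_1$ avoiding $D_3$. Similarly $C_2$ gives one from $y_1$ to $y_3$. This proves (2).

\medskip
Thus we may assume that $S_1=X$. Then $y_1,\dots,y_4$ are distinct and $C_2,C_3$ are pure. Let $G_1$ be the digraph of $(H_1,M_1)$. It is obtained from $G$ by deleting all the $D_i$ and adding the edges $y_1y_2,y_1y_4,y_3y_2,y_3y_4$ if they are missing. Call these four edges \emph{virtual}.

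\step{3}{$G_1$ has an asteroidal triple.}

If $H_1$ is not planar, this holds by induction. Otherwise $Q_X$ bounds a face, since $C_1$ is connected. We may assume that $(H_1,M_1)$ prefers $\{x_1x_2,x_3x_4\}$. By~\ref{prefer}, there are disjoint dicycles of $G_1$ through $y_1y_2$ and through $y_3y_4$. The face lies on the same side of both edges, say the left. Then the sets of faces on the right of the two dicycles are disjoint and closed, and each contains a sink of the dual. The dual also has a source, so (3) follows from~\ref{threefaces}.

\medskip
The three dicycles given by (3) contain at most two virtual edges in total. Replace one of these by a dipath through $D_2$ and the other by a dipath through $D_3$, as needed. This gives three disjoint dicycles of $G$. Let $Z$ be one of the original dicycles, and $Z'$ its replacement. Either $Z$ contains all of $y_1,\dots,y_4$, or $Z'$ avoids one of $D_2,D_3$. In both cases, every dipath of $G_1\setminus V(Z)$ gives a directed walk of $G\setminus V(Z')$ with the same ends. So the new dicycles form an asteroidal triple. This proves~\ref{nonplanarAT}.
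\end{proof}

\begin{proof}[Proof of~\ref{circular}]
A digraph with a circular drawing is weightable, and so has no bad triple. Any three disjoint dicycles in the drawing are nested, and the middle one separates the other two. So there is no asteroidal triple.

For the converse, we may assume that the digraph is simple and has at least three vertices. It is weightable by~\ref{known}. By~\ref{nonplanarAT} and~\ref{threefaces}, it has a diplanar drawing whose dual has only one source and one sink. Hence no two disjoint dicycles bound disjoint discs that are both on their right or both on their left. A 1-strong digraph with such a diplanar drawing has a circular drawing, by a theorem of Auer et al.~\cite{Auer}, in the form stated in~\cite[Section 7]{BCS}. This proves~\ref{circular}.
\end{proof}

\section{The algorithm}

\begin{thm}\label{algorithm}
For $\Lambda=\Z$ and for $\Lambda=\Z_2$, one can in linear time find a $\Lambda$-weighting of a given digraph, or determine that there is none.
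\end{thm}
\begin{proof}
We treat the strong components separately, and give weight zero to the edges between them. By~\ref{reduce} it suffices to handle a simple 2-strong digraph, with pair $(H,M)$ say. If it has at most seven vertices we use exhaustive search. Otherwise we apply~\ref{decomp}, and reject if $H$ is found not to be Pfaffian. It now suffices to handle $(H^+,M)$.

Root the decomposition, and number the pieces $J_1,\dots,J_s$ with parents before children. Let $H^i=J_1\cup\dots\cup J_i$, so that $H^{i-1}\cap J_i$ is a square $Q_i$ of both. Any pair with graph $J_i$ can be tested by~\ref{planaralg}, and we reject whenever a test fails. We describe the case $\Lambda=\Z$. For $\Lambda=\Z_2$ we choose traces arbitrarily and ignore preferences.

First put $M^s=M$, and for $i=s,\dots,2$ choose a trace $M^{i-1}$ of $M^i$ on $H^{i-1}$, as follows. If the trace is unique, take it. Otherwise the trace on $J_i$ is unique. Test it, and choose $M^{i-1}$ to include the matching of $Q_i$ that it prefers. By~\ref{sum}, if $(H^i,M^i)$ is weightable then the test succeeds and $(H^{i-1},M^{i-1})$ is weightable.

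Next test $(H^1,M^1)$. For $i=2,\dots,s$, suppose that we have a weighting of $(H^{i-1},M^{i-1})$. Take the trace of $M^i$ on $J_i$; if there are two, take the one that includes the matching of $Q_i$ preferred by $(H^{i-1},M^{i-1})$. Test it, and reject if the two preferences differ. By~\ref{sum}, every rejection is correct. If we do not reject, shift the weighting of $J_i$ to agree on $Q_i$, and so obtain a weighting of $(H^i,M^i)$. In both passes, step $i$ takes time linear in the size of $J_i$.

Repeated shifting might produce large integers, and we avoid this as follows. Let $G$ be the strong component being processed, and compute all weights modulo $2|V(G)|+1$. This loses nothing during the algorithm, which only adds and subtracts weights and distinguishes $1$ from $-1$. At the end, add a tension to make the weights zero on a spanning tree of $G$. In exact arithmetic the result would be the same as if we had started from a $0/1$-valued weighting, so every weight would have absolute value at most $|V(G)|$. Hence the weights are determined by their residues. This proves~\ref{algorithm}.
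\end{proof}

The case $\Lambda=\Z$ is~\ref{linear}. Once one $\Lambda$-weighting $w$ is known, a given function $w'$ is a $\Lambda$-weighting exactly when $w'-w$ is a tension on every strong component, and this can be checked in linear time using spanning trees. A digraph has no even dicycle if and only if the constant function $1$ is a $\Z_2$-weighting, so this proves~\ref{even}. Taking the constant function $1/g$ over the rationals, where $g$ is the length of some dicycle, we can likewise decide in linear time whether all dicycles of a digraph have the same length.

We have not shown how to find a $0/1$-valued weighting in linear time, nor how to exhibit a bad triple or an even dicycle in linear time when one exists.

\end{document}
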